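\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,array}
\usepackage{xcolor}
\usepackage[colorlinks,linkcolor=blue!50!black,citecolor=blue!50!black,urlcolor=blue!50!black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Om}{\Omega}
\newcommand{\wt}{\widetilde}
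\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\RD}{RD}

\title[Normal forms that lower equations cannot reach]{Normal forms that lower equations cannot reach: the trinomial sextic and the Bring--Jerrard form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The general quintic can be brought to the form $x^5+ax+b$ by solving equations of lower degree. Hamilton showed that Jerrard's procedure for removing further terms fails for the sextic, but not that every procedure fails. We prove this: no tower of radicals, equations of degree at most $5$ and trinomial sextics solves the general sextic. The tower may also use every algebraic function of one variable whose Galois closure has genus at most $24$, so lower equations cannot reduce the sextic to Wiman's curve either. For $n\ge6$ we show that lower equations cannot reach the form $x^n+ax+b$ if $n$ is a proper prime power or the number of points of a finite projective space. They also cannot reach the two-parameter forms $x^7+ax^3+bx+c$ and $x^8+ax^2+bx+c$. The height of the tower is not bounded in any of these statements. The obstruction is a decomposition group for a $p$-adic absolute value. Hilbert's sextic conjecture, which allows all algebraic functions of one variable, remains open.
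\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection*{Removing terms from an equation}
Let $k$ be an algebraically closed field of characteristic $0$, let $K=k(a_1,\dots,a_n)$, and let $f_n=x^n+a_1x^{n-1}+\dots+a_n$ be the general polynomial. A Tschirnhaus transformation replaces a root of $f_n$ by a polynomial in that root, chosen so that the new equation has fewer terms. The coefficients of the transformation are found from auxiliary equations, and the classical rule is that these must be lower than the equation to be solved \cite{Kle05,Wim27}.

Bring \cite{Bri86} removed three terms in this way. For $n=5$ this gives the trinomial $x^5+ax+b$, and for $n=6$ it gives $x^6+ax^2+bx+c$. Jerrard proposed a procedure for going further. Hamilton \cite{Ham36} found that it produces only a trivial substitution unless the degree is large; for four terms it requires $n\ge11$, which Sylvester \cite{Syl87} lowered to $n\ge10$. See \cite[\S2.2]{Heb21} for this history. Hamilton's analysis disposes of one procedure. It leaves open whether some other sequence of auxiliary equations turns the general sextic into a trinomial. This is the first case, after Abel's theorem, of Wiman's problem of finding the least degree in which a given number of terms can be removed \cite{Wim27}. It is also a special case of Hilbert's sextic conjecture \cite{Hil27}, which predicts that algebraic functions of one variable never suffice to solve the sextic. We answer it negatively.

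\subsection*{Towers}
A \emph{tower} is a chain $K=K_0\subseteq K_1\subseteq\dots\subseteq K_r$ of fields in which each \emph{step} $K_i/K_{i-1}$ is the splitting field of a polynomial over $K_{i-1}$. It \emph{solves} $f_n$ if $f_n$ has a root in $K_r$. A step is \emph{lower} if $A_n$ is not a quotient of a subgroup of its Galois group (Definition~\ref{def:steps}). Equations of degree less than $n$ and radicals of every order give lower steps. So do the modular and division equations of elliptic curves when $n\ge6$ (Remark~\ref{rem:lower}). If lower steps reduce $f_n$ to some normal form, then one more step, given by an equation in that form, solves $f_n$. We prove the stronger statement that $f_n$ stays unsolved however often the normal form is used.

\subsection*{Results}
The first two theorems concern the sextic.

\begin{thmA}[Theorem~\ref{thm:tri}]
No tower of lower steps and splitting fields of trinomial sextics solves the general sextic. Its Galois group over the top of such a tower still contains $A_6$.
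\end{thmA}
Thus four is the least number of terms to which lower equations can reduce the general sextic (Corollary~\ref{cor:four}). The proof reduces the roots of a trinomial modulo $2$, where every three of them satisfy one of two quadratic relations. This is incompatible with the action of $A_6$.

\begin{thmB}[Theorem~\ref{thm:genus}]
Theorem~A remains true if the tower may also use every algebraic function of one variable whose Galois closure has genus at most $24$.
\end{thmB}
Klein reduced equations with group $\PSL_2(\F_7)$ to one parameter by cutting his invariant quartic curve with a line (see \cite[\S1]{FW25}). For $A_6$ the corresponding curve is Wiman's plane sextic, of genus $10$ \cite{Wim96}, and cutting it with a line requires another sextic equation. By Theorem~B, no sequence of lower equations can replace that equation (Corollary~\ref{cor:wiman}). The reason is that in characteristic $2$ a curve with a faithful action of $A_6$ has genus at least $25$. Theorems~A and~B also hold for the one-parameter equation $x^6+x^4+x^3=t$ (Example~\ref{ex:one}).

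For a prime power $q$ write $[i]=(q^i-1)/(q-1)$.

\begin{thmC}[Theorem~\ref{thm:higher}]
Let $n\ge6$ and $s\ge2$, and fix one of the following normal forms:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $x^n+c_{s-1}x^{[s-1]}+\dots+c_2x^{q+1}+c_1x+c_0$, where $n=[s]$;
\item $x^n+c_{s-1}x^{p^{s-2}}+\dots+c_2x^{p}+c_1x+c_0$, where $n=p^s$ with $p$ prime.
\end{enumerate}
No tower of lower steps and splitting fields of polynomials in that form solves $f_n$.
\end{thmC}
For $s=2$ both forms are the Bring--Jerrard form $x^n+c_1x+c_0$, and for larger $s$ they contain it. So that form is out of reach for infinitely many $n$, including every $n$ with $6\le n\le18$ other than $11$. The case $n=7$ says that lower equations cannot remove the quadratic term from Hilbert's septic $x^7+ax^3+bx^2+cx+1$. For Wiman's problem we obtain that removing four terms requires $n\ge7$, and removing five requires $n\ge9$ (Corollary~\ref{cor:BJ}). Table~\ref{tab:A} summarises the cases.

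\begin{table}[tbp]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{@{}lllll@{}}
\toprule
$n$ & normal form & prime & obstruction after reduction & reference\\
\midrule
$6$ & any trinomial & $2$ & quadratic relations among roots & Thm.~\ref{thm:tri}\\
$6$ & Galois closure of genus $\le24$ & $2$ & no such $A_6$-curve & Thm.~\ref{thm:genus}\\
$7$ & $x^7+ax^3+bx+c$ & $2$ & roots form $\PP^2(\F_2)$ & Thm.~\ref{thm:higher}(a)\\
$8$ & $x^8+ax^2+bx+c$ & $2$ & roots form $\F_2^3$ & Thm.~\ref{thm:higher}(b)\\
$[s]$, $s\ge2$ & $x^n+ax+b$ & $p\mid q$ & roots form $\PP^{s-1}(\F_q)$ & Cor.~\ref{cor:BJ}\\
$p^s$, $s\ge2$ & $x^n+ax+b$ & $p$ & roots form $\F_p^s$ & Cor.~\ref{cor:BJ}\\
\bottomrule
\end{tabular}
\caption{Normal forms that lower equations cannot reach ($n\ge6$).}\label{tab:A}
\end{table}

\subsection*{Relation to earlier work}
Most of the literature gives upper bounds. The best published bound for the resolvent degree in large degree is $\RD(n)\le n-2-\lfloor\sqrt{n-2}\rfloor$, due to Reichstein and Scavia \cite{RS26}. They also record that it is unknown whether $\RD(n)>1$ for any $n$. We do not decide this.

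The known lower bounds restrict the auxiliary equations. Essential dimension \cite{BR97} allows none. Essential dimension at a prime $p$ allows towers of degree prime to $p$, but for $S_6$ it exceeds $1$ only for $p=2,3$ \cite{MR09}, so it cannot allow square roots and cube roots together. Farb and Wolfson study a single auxiliary equation of bounded degree. They prove that one auxiliary equation of degree at most $6$ cannot reduce the generic $A_7$-equation to one parameter \cite[Cor.~1.7]{FW25}. Shukla \cite[\S9]{Shu26} shows that the least degree of an extension reducing $f_n$ to one parameter is divisible by $6$ for $n\ge6$. Those results exclude all one-parameter forms for small extensions. Ours exclude particular forms for arbitrary towers of lower steps, and neither kind of result implies the other. We know of no earlier proof that a normal form with nonsolvable Galois group is out of reach of all such towers. Abhyankar \cite{Abh97b} treats towers for the sextic in a different setting, where division is not allowed.

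The tools have precedents. P\'al \cite{Pal04} constructs curves without solvable points by letting a nonsolvable Galois group act on a degenerate fibre, and our obstruction is of the same nature. Following the image of one decomposition group through field extensions is the technique of \cite[\S7]{Shu26}, where the valuation is trivial on $k$ and the groups are abelian. Reduction modulo $p$ is used for essential dimension in \cite{BRV18} and for resolvent degree in \cite{Rei25}. Edens and Reichstein \cite{ER26} use small Galois groups in characteristic $p$ to bound resolvent degree from above. The Galois theory of projective polynomials, which appears in Lemma~\ref{lem:proj}, is Abhyankar's \cite{Abh97}. Polynomials such as $x^6+x+t$ in characteristic $2$ belong to the families studied in \cite{AOS94,AY95}. We claim no novelty for these Galois groups in characteristic $p$. The contribution is their use as an obstruction in characteristic $0$, for arbitrary values of the coefficients.

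\subsection*{Why a prime}
Galois groups alone cannot separate $f_6$ from $x^6+ax+b$, since both have group $S_6$. They behave differently modulo $2$. The general sextic keeps its group, because it has an absolute value that treats the six roots symmetrically. A trinomial sextic never keeps $A_6$, whatever its coefficients are. The property ``no decomposition group involves $A_6$'' passes through towers of any height. This is why we need no bound on the number or the degrees of the auxiliary equations.

\subsection*{Roadmap}
Section~\ref{sec:conv} sets up notation and states the facts that we quote. Section~\ref{sec:tower} proves the criterion on which the three theorems rest. Sections~\ref{sec:tri}, \ref{sec:genus} and~\ref{sec:higher} prove Theorems~A, B and~C. Section~\ref{sec:open} describes the cases that remain.

\section{Conventions and background}\label{sec:conv}

\subsection{Steps and towers}
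The field $k$ is algebraically closed of characteristic $0$. The field $K\supseteq k$ is usually $k(a_1,\dots,a_n)$, but any extension of $k$ is allowed. We fix an algebraic closure $\Om$ of $K$ and form all splitting fields in it. The letter $M$ denotes a field with $K\subseteq M\subseteq\Om$.

A finite group \emph{involves} a group $S$ if $S$ is a quotient of one of its subgroups. If $G$ involves a simple group $S$ and $N$ is normal in $G$, then $N$ or $G/N$ involves $S$.

\begin{definition}\label{def:steps}
Fix $n\ge5$, and let $M'/M$ be a finite Galois extension.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It is a \emph{lower step} if $\Gal(M'/M)$ does not involve $A_n$.
\item It is a \emph{step of genus $\le g$} if $M'=MF$, where $F/E$ is a finite Galois extension of function fields of one variable over $k$, with $E\subseteq M$ and $F\subseteq\Om$, and $F$ has genus at most $g$.
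\end{enumerate}
We say that lower equations \emph{reduce} $f_n$ to a given form if there are a tower of lower steps with top $K_r$, a root $\xi$ of $f_n$, and a generator of $K_r(\xi)/K_r$ whose minimal polynomial has that form.
\end{definition}

Substituting a nonconstant element of $M$ into an algebraic function of one variable, and adjoining all its values, is a step as in (b). The field $F$ is then the Galois closure of the function.

\begin{remark}\label{rem:lower}
(i) Each kind of step that we consider keeps its kind when the base field is enlarged. Hence a tower that adjoins one root at a time is contained in a tower of splitting fields of the same kinds. For the same reason, Theorems~A and~C over $k$ imply the same statements over every subfield of $k$.

(ii) Modular and division equations of elliptic curves have Galois groups involved in $\GL_2(\Z/N)$. By Dickson's theorem, a nonabelian simple group involved in $\GL_2(\Z/N)$ is $A_5$ or $\PSL_2(\F_\ell)$ with $\ell$ prime. So these equations give lower steps for $n\ge6$.
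\end{remark}

\subsection{Absolute values and decomposition groups}
Absolute values are real-valued and non-archimedean. One with $|p|<1$ is called \emph{$p$-adic}. An absolute value extends to every purely transcendental extension by the Gauss norm, and to every algebraic extension. In particular $k$ has a $p$-adic absolute value for each prime $p$.

Suppose that $\Om$ carries a $p$-adic absolute value. We write $\wt N$ for the residue field of a subfield $N$, and $\tilde z$ for the residue of an element with $|z|\le1$. The fields $\wt k$ and $\wt\Om$ are algebraically closed of characteristic $p$, and $\wt\Om$ is algebraic over $\wt K$. For a finite Galois extension $N/N_0$ of subfields of $\Om$, the decomposition group is
\[
D(N/N_0)=\{\gamma\in\Gal(N/N_0):\ |\gamma z|=|z|\text{ for all }z\in N\}.
\]
Each $\gamma$ in this group induces an automorphism $\tilde\gamma$ of $\wt N$ over $\wt N_0$. If $N$ is the splitting field of $h\in M[x]$, we write $D(h/M)$ for $D(N/M)$ and regard it as a group of permutations of the roots. We use two standard facts \cite[Ch.~II, \S9]{Neu99}.
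\begin{itemize}[leftmargin=3em]
\item[(D1)] If $N\subseteq N'$ are finite Galois over $N_0$, then restriction $D(N'/N_0)\to D(N/N_0)$ is surjective.
\item[(D2)] The extension $\wt N/\wt N_0$ is normal, and $D(N/N_0)\to\Aut(\wt N/\wt N_0)$ is surjective. Its kernel, the inertia group, is solvable.
\end{itemize}
The next fact is needed only for Theorem~B.

\begin{fact}[genus inequality, {\cite{Mat87,GMP89}}]\label{fact:genus}
Let $F$ be a function field of one variable over the algebraically closed field $k$, equipped with an absolute value. Then either $\wt F=\wt k$, or $\wt F$ is a function field of one variable over $\wt k$ whose genus is at most that of $F$.
\end{fact}

\section{Decomposition groups along a tower}\label{sec:tower}

\begin{definition}\label{def:full}
A separable polynomial $f\in K[x]$ of degree $n$ is \emph{full at $p$} if $D(f/K)\supseteq A_n$ for some $p$-adic absolute value on $\Om$.
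\end{definition}

\begin{proposition}[the tower criterion]\label{prop:tower}
Let $f\in K[x]$ be separable of degree $n\ge5$, and fix an absolute value on $\Om$ with $D(f/K)\supseteq A_n$. Let $K=K_0\subseteq\dots\subseteq K_r$ be a tower in which no group $D(K_i/K_{i-1})$ involves $A_n$. Then the Galois group of $f$ over $K_r$ contains $A_n$. The hypothesis on $D(K_i/K_{i-1})$ holds for every lower step.
\end{proposition}
\begin{proof}
Choose a finite Galois extension $N/K$ containing $K_r$ and the roots of $f$. Put $D_i=D(N/K_i)$, and let $\varphi\colon D_0\to S_n$ be the action on the roots. By (D1), $\varphi(D_0)\supseteq A_n$.

The group $D_i$ is the kernel of restriction $D_{i-1}\to D(K_i/K_{i-1})$. So $D_i$ is normal in $D_{i-1}$, and $D_{i-1}/D_i$ does not involve $A_n$. Suppose that $\varphi(D_{i-1})\supseteq A_n$. Its normal subgroup $\varphi(D_i)$ either contains $A_n$ or is trivial, since $n\ge5$. If it were trivial, $D_{i-1}/D_i$ would surject onto $\varphi(D_{i-1})$ and would involve $A_n$. Hence $\varphi(D_i)\supseteq A_n$.

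By induction $\varphi(D_r)\supseteq A_n$, and $D_r\subseteq\Gal(N/K_r)$. The last assertion holds because $D(K_i/K_{i-1})$ is a subgroup of $\Gal(K_i/K_{i-1})$.
\end{proof}

\begin{lemma}[the general polynomial]\label{lem:general}
The polynomial $f_n$ is full at every prime.
\end{lemma}
\begin{proof}
Its roots $x_1,\dots,x_n$ are algebraically independent over $k$, and its splitting field is $L=k(x_1,\dots,x_n)$. Take a $p$-adic absolute value on $k$, and give a polynomial in the $x_i$ the largest absolute value of its coefficients. This Gauss norm on $L$ is invariant under $S_n$. For any extension of it to $\Om$ we have $D(f_n/K)=S_n$.
\end{proof}

The three theorems now reduce to showing that certain steps have small decomposition groups. We have no control over the coefficients that occur in a tower. The following lemma replaces such control.

\begin{lemma}[equidistant roots]\label{lem:equi}
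Let $h\in M[x]$ be monic of degree $n\ge5$, and suppose that $D=D(h/M)$ involves $A_n$. Then $h$ has $n$ distinct roots $y_1,\dots,y_n$, and $D\supseteq A_n$. There are real numbers $0<\rho\le R$ with
\[
|y_i|=R\quad\text{for all }i,\qquad |y_i-y_j|=\rho\quad\text{for all }i\ne j .
\]
\end{lemma}
\begin{proof}
The group $D$ acts faithfully on the set of distinct roots, and $|D|\ge n!/2>(n-1)!$. So there are $n$ roots, and $D$ has index at most $2$ in $S_n$. Thus $D$ is doubly transitive. It preserves the absolute value, which gives the two equalities. The inequality $\rho\le R$ is the ultrametric inequality.
\end{proof}

\begin{example}[one parameter]\label{ex:one}
Let $K=k(t)$ and $g=x^6+x^4+x^3$. We show that $g-t$ is full at $2$. Give $K$ a $2$-adic Gauss norm, so that $\wt K=\wt k(\tilde t)$. The reduction $g-\tilde t$ is irreducible and separable. By (D2) it suffices to show that its Galois group $G$ contains $A_6$.

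Over $\tilde t=0$ we have $g=x^3(x^3+x+1)$. The ramification there is tame, and it gives a $3$-cycle in $G$. If $G$ were imprimitive, L\"uroth's theorem would give $g=u\circ v$ with $u,v\in\wt k[x]$ monic of degree greater than $1$ and $u(0)=v(0)=0$. If $v=x^2+\alpha x$, the coefficient of $x^5$ gives $\alpha=0$, so $g\in\wt k[x^2]$, which is false. If $v=x^3+\alpha x^2+\beta x$ and $u=x^2+\lambda x$, the coefficients of $x^4$, $x^3$ and $x$ give $\alpha=\lambda=1$ and $\beta=0$. The coefficient of $x^2$ is then $1$, which is also false. So $G$ is primitive and contains a $3$-cycle, and $G\supseteq A_6$ by Jordan's theorem.
\end{example}

\section{Trinomial sextics at the prime 2}\label{sec:tri}

In this section and the next, $n=6$ and the absolute value on $\Om$ is $2$-adic.

\begin{theorem}[trinomials do not solve the sextic]\label{thm:tri}
Let $f\in K[x]$ be a sextic that is full at $2$, for instance $f=f_6$. Let $K=K_0\subseteq\dots\subseteq K_r$ be a tower in which each step is lower or is the splitting field of a sextic with at most three nonzero terms. Then the Galois group of $f$ over $K_r$ contains $A_6$.
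\end{theorem}

The theorem follows from a statement about a single step.

\begin{proposition}\label{prop:tri}
If $h\in M[x]$ is a sextic with at most three nonzero terms, then $D(h/M)$ does not involve $A_6$.
\end{proposition}
\begin{proof}
Step 1: reduction to $x^6+ax+b$. If $h(0)=0$, the Galois group of $h$ embeds in $S_5$. So we may take $h=x^6+ax^m+b$ with $b\ne0$ and $1\le m\le5$. For $m=2,3,4$ the polynomial lies in $M[x^2]$ or $M[x^3]$, and its Galois group is solvable. Replacing $x$ by $1/x$ turns $m=5$ into $m=1$ without changing the splitting field. So let $h=x^6+ax+b$, and suppose that $D=D(h/M)$ involves $A_6$. We use the notation of Lemma~\ref{lem:equi}.

Step 2: the roots have distinct residues. Put $z_i=y_i/y_1$. These elements have absolute value $1$, and
\[
P:=\prod_{i=1}^6(x-\tilde z_i)=x^6+\alpha x+\beta\qquad\text{for some }\alpha,\beta\in\wt\Om .
\]
If $\rho<R$, then every $\tilde z_i$ equals $1$, and $P=(x+1)^6=x^6+x^4+x^2+1$. This is not of the displayed form. So $\rho=R$, and the $\tilde z_i$ are distinct.

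Step 3: a quadratic relation. Let $e_1,e_2,e_3$ be the elementary symmetric functions of $\tilde z_1,\tilde z_2,\tilde z_3$. The second divided difference of $P$ at these three roots is zero. The terms $\alpha x+\beta$ contribute nothing to it, and $x^6$ contributes the complete homogeneous symmetric polynomial of degree $4$. Hence
\[
0=e_1^4-3e_1^2e_2+e_2^2+2e_1e_3=(e_2+\omega e_1^2)(e_2+\omega^2e_1^2),
\]
where $\omega\in\wt k$ is a primitive cube root of unity and the second equality uses characteristic $2$. Choose $\omega$ so that the first factor vanishes. Then $\tilde z_3$ is a root of
\[
Q(X)=\tilde z_1\tilde z_2+(\tilde z_1+\tilde z_2)X+\omega\,(\tilde z_1+\tilde z_2+X)^2 .
\]
The coefficient of $X^2$ is $\omega$, so $Q$ has degree $2$.

Step 4: too many roots. For each $j\in\{3,4,5,6\}$ there is $\gamma\in A_6\subseteq D$ that fixes $y_1$ and $y_2$ and sends $y_3$ to $y_j$. The automorphism $\tilde\gamma$ fixes $\tilde z_1$, $\tilde z_2$ and $\omega$, and it sends $\tilde z_3$ to $\tilde z_j$. So $Q$ vanishes at the four distinct elements $\tilde z_3,\dots,\tilde z_6$, a contradiction.
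\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tri}]
Choose the absolute value so that $D(f/K)\supseteq A_6$; for $f_6$ this is possible by Lemma~\ref{lem:general}. By Proposition~\ref{prop:tri}, every step satisfies the hypothesis of Proposition~\ref{prop:tower}.
\end{proof}

\begin{corollary}[the number of terms]\label{cor:four}
The least number of terms in a form to which lower equations reduce the general sextic is four.
\end{corollary}
\begin{proof}
Bring's transformation reaches $x^6+ax^2+bx+c$ \cite{Bri86,Ham36}. Suppose that a tower of lower steps reaches a form with at most three terms. By Proposition~\ref{prop:tower}, $f_6$ is irreducible over the top of the tower, so the new polynomial has degree $6$. Its splitting field contains a root of $f_6$, contrary to Theorem~\ref{thm:tri}.
\end{proof}

\section{Algebraic functions of small genus}\label{sec:genus}

\begin{theorem}[small genus does not help]\label{thm:genus}
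Theorem~\ref{thm:tri} remains true if steps of genus $\le24$ are allowed as well.
\end{theorem}

\subsection{Curves with an action of \texorpdfstring{$A_6$}{A6} in characteristic 2}
Let a finite group $G$ act faithfully on a smooth projective connected curve $Y$ of genus $g$ over an algebraically closed field of characteristic $2$. Let $g_0$ be the genus of $Y/G$. For a branch point, let $G_0\supseteq G_1\supseteq\cdots$ be the lower ramification groups at a point above it, and put
\[
\delta=\frac1{|G_0|}\sum_{i\ge0}(|G_i|-1).
\]
The Hurwitz formula is
\begin{equation}\label{eq:RH}
2g-2=|G|\,\chi,\qquad \chi=2g_0-2+\sum\delta,
\end{equation}
with the sum taken over the branch points. Each $G_i$ is normal in $G_0$, the group $G_1$ is a $2$-group, and $G_0/G_1$ is cyclic of odd order. The filtration of a subgroup is obtained by intersection \cite[Ch.~IV]{Ser79}. For an involution in $G_1$, the largest $m$ such that it lies in $G_m$ is odd \cite[Prop.~3.7.8]{Sti09}.

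\begin{proposition}\label{prop:25}
If $G=A_6$, then $g\ge25$.
\end{proposition}
\begin{proof}
Step 1: $\chi>0$. In characteristic $2$ the group $\PGL_2$ has no element of order $4$, while $A_6$ has one. The automorphism group of a curve of genus $1$ is solvable. So $g\ge2$.

Step 2: the values of $\delta$. The elements of $A_6$ have order at most $5$, and its Sylow $2$-subgroups have order $8$. There are three cases.
\begin{itemize}[leftmargin=2em]
\item $G_1=1$. Then $G_0$ has order $3$ or $5$, and $\delta=\frac23$ or $\frac45$.
\item $G_0=G_1$, of order $e\in\{2,4,8\}$. Then $\delta\in\frac18\Z$ and $\delta\ge2(e-1)/e$. For $e=2$ we have $\delta=(m+1)/2$ with $m$ odd. So $\delta=1$ or $\delta\ge\frac32$.
\item $G_0\ne G_1\ne1$. An element of $G_0$ of order $3$ or $5$ commutes with no involution, so it acts without fixed points on $G_1\smallsetminus\{1\}$. This set has $1$, $3$ or $7$ elements. Hence $|G_1|=4$ and $G_0\cong A_4$. By normality, $G_1=\dots=G_m$ and $G_{m+1}=1$ for some $m$, which is odd. So $\delta=(11+3m)/12$ lies in $\frac16\Z$, and $\delta=\frac76$ or $\delta\ge\frac53$.
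\end{itemize}
In every case $\delta\in\{\frac23,\frac45,1,\frac76\}$ or $\delta\ge\frac32$.

Step 3: $\chi\ge\frac2{15}$. If $g_0\ge1$, then $\chi>0$ forces $\chi\ge\frac23$. Let $g_0=0$; there is then at least one branch point.

Suppose that there is exactly one. Then $\delta>2$, so $\chi$ lies in $\frac16\Z$ or in $\frac18\Z$. In the first case $\chi\ge\frac16$. In the second, $360\chi=2g-2$ is even, so $\chi\ge\frac14$.

Suppose that there are two. If one of them has $\delta\ge\frac32$, then $\chi\ge\frac32+\frac23-2=\frac16$. Otherwise $\chi>0$ leaves only the pairs $(1,\frac76)$ and $(\frac76,\frac76)$, and again $\chi\ge\frac16$.

Suppose that there are at least three. The triple $(\frac23,\frac23,\frac23)$ gives $\chi=0$, and every other possibility gives $\chi\ge\frac23+\frac23+\frac45-2=\frac2{15}$.

By \eqref{eq:RH}, $2g-2\ge48$.
\end{proof}

\subsection{Proof of the theorem}

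\begin{proof}[Proof of Theorem~\ref{thm:genus}]
By Propositions~\ref{prop:tower} and~\ref{prop:tri}, it suffices to show that $D(MF/M)$ does not involve $A_6$ when $F/E$ is as in Definition~\ref{def:steps}(b) and $F$ has genus at most $24$. Restriction to $F$ embeds $D(MF/M)$ in $D(F/E)$. Suppose that $D(F/E)$ involves $A_6$.

By (D2) the inertia group is solvable, so the image $H$ of $D(F/E)$ in $\Aut(\wt F/\wt k)$ involves $A_6$. In particular $\wt F\ne\wt k$. By Fact~\ref{fact:genus}, $\wt F$ is a function field of one variable of genus at most $24$. Choose $H_2\trianglelefteq H_1\le H$ with $H_1/H_2\cong A_6$. Then $A_6$ acts faithfully on the fixed field $\wt F^{H_2}$, whose genus is also at most $24$. This contradicts Proposition~\ref{prop:25}.
\end{proof}

\begin{corollary}[Wiman's curve]\label{cor:wiman}
Let $W$ be a curve over $k$ of genus at most $24$ with a faithful action of $A_6$. There is no tower of lower steps over whose top the splitting field of $f_6$ is induced from the cover $W\to W/A_6$.
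\end{corollary}
\begin{proof}
One further step, of genus $\le24$, would solve $f_6$.
\end{proof}

The corollary applies to Wiman's sextic and to the curve of genus $19$ described in \cite{Yos21}.

\begin{remark}[limits of the method]\label{rem:limits}
(i) The proof uses only the genus of the residue fields $\wt F$, for absolute values extending the chosen one on $k$. It therefore also allows curves of any genus that are Mumford curves for that absolute value, since their residue curves are rational.

(ii) The argument cannot allow all algebraic functions of one variable. The function defined by $x^6+x^4+x^3=t$ has a $2$-adic decomposition group containing $A_6$ (Example~\ref{ex:one}), so Proposition~\ref{prop:tower} at the prime $2$ does not apply to towers that use it.
\end{remark}

\section{The Bring--Jerrard form in higher degree}\label{sec:higher}

Let $q$ be a power of a prime $p$, and put $[i]=(q^i-1)/(q-1)$, so that $[0]=0$ and $[1]=1$. For $s\ge2$ we consider the forms
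\begin{align}
h&=x^n+\sum_{i=0}^{s-1}c_i\,x^{[i]}, && n=[s],\label{eq:proj}\\
h&=x^n+\sum_{i=0}^{s-2}c_{i+1}\,x^{p^i}+c_0, && n=p^s.\label{eq:aff}
\end{align}
The absolute value on $\Om$ is $p$-adic throughout the section.

\begin{theorem}\label{thm:higher}
Let $n\ge6$, and let $f\in K[x]$ have degree $n$ and be full at $p$, for instance $f=f_n$. Suppose that either
\begin{enumerate}[label=\textup{(\alph*)}]
\item $n=[s]$, and each step of a tower is lower or splits a polynomial of the form \eqref{eq:proj}; or
\item $n=p^s$, and each step of a tower is lower or splits a polynomial of the form \eqref{eq:aff}.
\end{enumerate}
Here a step splits $h$ if it is the splitting field of $h$. Then the Galois group of $f$ over the top of the tower contains $A_n$.
\end{theorem}

\subsection{Projective forms}

\begin{lemma}\label{lem:proj}
Let $h\in M[x]$ have the form \eqref{eq:proj}, with $n\ge6$. Then $D(h/M)$ does not involve $A_n$.
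\end{lemma}
\begin{proof}
Suppose that it does, and use the notation of Lemma~\ref{lem:equi}.

Step 1: the roots have distinct residues. Since $n-1=q[s-1]>[s-1]$, the polynomial $h$ has no term in $x^{n-1}$, and $\sum_jy_j=0$. Also $n\equiv1\pmod p$, so $|n|=1$. Hence
\[
R=|ny_1|=\Bigl|\sum_j(y_1-y_j)\Bigr|\le\rho .
\]
So $\rho=R$, and the elements $z_i=y_i/y_1$ have distinct nonzero residues.

Step 2: the residues form a projective space. Scaling the variable preserves the form \eqref{eq:proj}. Therefore
\[
P:=\prod_i(x-\tilde z_i)=\sum_{i=0}^s\alpha_ix^{[i]},\qquad\alpha_s=1,\quad\alpha_0\ne0 .
\]
The polynomial $uP(u^{q-1})=\sum_i\alpha_iu^{q^i}$ is separable and $\F_q$-linear. Its roots in $\wt\Om$ form an $\F_q$-vector space $V$ of dimension $s$. The map $u\mapsto u^{q-1}$ identifies the set $\PP(V)$ of lines in $V$ with $\{\tilde z_1,\dots,\tilde z_n\}$.

Step 3: a point stabiliser acts projectively. Let $\gamma\in D$ fix $y_1$. Then $\tilde\gamma$ permutes the $\tilde z_i$ as $\gamma$ permutes the $y_i$, so it fixes the coefficients of $P$. Extend it to an automorphism of $\wt\Om$. The extension preserves $V$, and it is $\F_q$-linear because it fixes $\wt k\supseteq\F_q$. Thus every even permutation of $\PP(V)$ that fixes the point $\tilde z_1$ lies in $\PGL(V)$.

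Step 4: the contradiction. If $s=2$, take a $3$-cycle fixing $\tilde z_1$. It fixes $n-3\ge3$ points of a projective line, which is impossible for a nontrivial element of $\PGL_2(\F_q)$. If $s\ge3$, the other $n-1$ points contain a pair that is collinear with $\tilde z_1$ and a pair that is not. The group $A_{n-1}$ is doubly transitive on these points, so it does not preserve collinearity.
\end{proof}

\subsection{Prime-power degree}
When $p$ divides $n$, the roots may be congruent to one another, so that $\rho<R$. We then have to translate the variable before reducing. Translation creates new terms, and the main point is that those which are not additive vanish in the reduction.

\begin{lemma}\label{lem:aff}
Let $h\in M[x]$ have the form \eqref{eq:aff}, with $n\ge6$. Then $D(h/M)$ does not involve $A_n$.
\end{lemma}
\begin{proof}
Suppose that it does, and use the notation of Lemma~\ref{lem:equi}. Note that $n\ge8$.

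Step 1: translation. Write
\[
y_1^{-n}h(y_1x)=x^n+\sum_{i=0}^{s-2}\alpha_ix^{p^i}+\beta .
\]
The roots of this polynomial have absolute value $1$, so $|\alpha_i|\le1$. Put $\sigma=\rho/R\le1$, and expand $y_1^{-n}h(y_1(1+x))=\sum_jg_jx^j$. Its roots are the elements $y_i/y_1-1$. One of them is $0$ and the others have absolute value $\sigma$. Hence $g_0=0$, and for $1\le j\le n$ we have
\begin{equation}\label{eq:gj}
g_j=\binom nj+\sum_{i=0}^{s-2}\alpha_i\binom{p^i}j,\qquad |g_j|\le\sigma^{n-j}.
\end{equation}
Recall that for $1\le j\le p^i$ the $p$-adic valuation of $\binom{p^i}j$ is $i-v_p(j)$.

Step 2: if $j\ge1$ is not a power of $p$, then $|g_j|<\sigma^{n-j}$. For such $j$ every binomial coefficient in \eqref{eq:gj} is divisible by $p$. This settles the case $\sigma=1$.

Let $\sigma<1$, and put $e=n/p$ and $\eta=\sigma^{n-e}$. No exponent $p^i$ in the sum is as large as $e$, so $g_e=\binom ne$, which has absolute value $|p|$. Therefore
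\begin{equation}\label{eq:eta}
|p|\le\eta,\qquad \eta^2\le\sigma^n,
\end{equation}
where the second inequality holds because $2(n-e)\ge n$. Next take $j=p^i$ in \eqref{eq:gj}, with $i\le s-2$. We have $|g_{p^i}|\le\eta$, and every term on the right other than $\alpha_i$ has absolute value at most $|p|\le\eta$. So $|\alpha_i|\le\eta$.

Now let $j$ not be a power of $p$. By \eqref{eq:eta},
\[
\Bigl|\alpha_i\binom{p^i}j\Bigr|\le\eta\,|p|\le\sigma^n<\sigma^{n-j}.
\]
If $e\nmid j$, then $|\binom nj|\le|p|^2\le\sigma^n<\sigma^{n-j}$. If $e\mid j$, then $j>e$, and $|\binom nj|\le|p|\le\sigma^{n-e}<\sigma^{n-j}$. Every term of $g_j$ thus satisfies the required bound.

Step 3: the residues form a group. Put $\pi=y_2/y_1-1$, so that $|\pi|=\sigma$, and put
\[
z_i=\frac{y_i-y_1}{y_2-y_1}.
\]
The $z_i$ have absolute value at most $1$ and distinct residues. They are the roots of $\sum_jg_j\pi^{j-n}x^j$. By Step~2 the reduction of this polynomial involves only the monomials $x^{p^i}$, so it is additive. Its set of roots $V=\{\tilde z_1,\dots,\tilde z_n\}$ is therefore a subgroup of $\wt\Om$.

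Step 4: the contradiction. Let $\gamma\in A_n\subseteq D$ be a $3$-cycle fixing $y_1$ and $y_2$. Then $\tilde\gamma$ is an automorphism of the group $V$ with exactly $n-3$ fixed points. These form a proper subgroup, so $n-3\le n/2$. This contradicts $n\ge8$.
\end{proof}

\subsection{Proof of the theorem and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:higher}]
Choose a $p$-adic absolute value with $D(f/K)\supseteq A_n$; for $f_n$ use Lemma~\ref{lem:general}. Apply Proposition~\ref{prop:tower}, using Lemma~\ref{lem:proj} in case (a) and Lemma~\ref{lem:aff} in case (b).
\end{proof}

\begin{corollary}\label{cor:BJ}
\begin{enumerate}[label=\textup{(\alph*)}]
\item Let $n\ge6$ equal $(q^s-1)/(q-1)$ or $p^s$, with $s\ge2$. Then lower equations do not reduce $f_n$ to $x^n+ax+b$. This covers all $n$ with $6\le n\le32$ except $11$, $19$, $22$, $23$ and $29$.
\item Lower equations do not reduce $f_7$ to $x^7+ax^3+bx+c$, or $f_8$ to $x^8+ax^2+bx+c$.
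\item Let $n>m$, and suppose that lower equations reduce $f_n$ to a form without the terms $x^{n-1},\dots,x^{n-m}$. If $m=4$, then $n\ge7$. If $m=5$, then $n\ge9$.
\end{enumerate}
\end{corollary}
\begin{proof}
As in Corollary~\ref{cor:four}, a reduction to one of these forms would give a tower that solves $f_n$. The trinomial in (a) has the form \eqref{eq:proj} or \eqref{eq:aff}. The forms in (b) are \eqref{eq:proj} with $(q,s)=(2,3)$ and \eqref{eq:aff} with $(p,s)=(2,3)$. In (c), the case $n=m+1$ gives a binomial, which defines a lower step, so it is excluded by Proposition~\ref{prop:tower}. The remaining cases are $(m,n)=(4,6)$, $(5,7)$ and $(5,8)$, and these are excluded by (a) and (b).
\end{proof}

\begin{remark}[checks]\label{rem:checks}
(i) The quintic trinomial has the form \eqref{eq:proj} with $q=4$ and $s=2$. The first three steps of the proof of Lemma~\ref{lem:proj} apply to it. The last does not, because $\PGL_2(\F_4)\cong A_5$. This agrees with Bring's theorem.

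(ii) The sextic trinomial $x^6+ax+b$ has the form \eqref{eq:proj} with $q=5$. So Theorem~A for $f_6$ has a second proof at the prime $5$. We used the prime $2$ because Theorem~B needs one absolute value that serves for trinomials and curves together.
\end{remark}

\section{Open problems}\label{sec:open}

\subsection*{The remaining degrees}
\begin{question}
Is there any $n\ge6$ for which lower equations reduce $f_n$ to $x^n+ax+b$?
\end{question}
The first degree not covered by Corollary~\ref{cor:BJ} is $11$. Our proofs depend on a finite geometry carried by the roots modulo $p$, and we have no substitute for it in general.

\subsection*{Four terms from the septic and the octic}
\begin{question}
Can lower equations reduce $f_7$ to $x^7+ax^2+bx+c$, or $f_8$ to $x^8+ax^3+bx^2+cx+d$?
\end{question}
The conjectures $\RD(7)=3$ and $\RD(8)=4$ predict that equations of lower degree cannot do so. Neither form is of type \eqref{eq:proj} or \eqref{eq:aff}.

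\subsection*{Arbitrary curves}
\begin{question}
Is there any curve with a faithful action of $A_6$ to which lower equations reduce the general sextic?
\end{question}
By Corollary~\ref{cor:wiman} such a curve has genus at least $25$. More precisely, Proposition~\ref{prop:tower} and (D2) show that for every prime $p$ its function field has an $A_6$-invariant $p$-adic absolute value, with $A_6$ acting faithfully on the residue field. For curves that pass this test at every prime, a different argument is needed.

\end{document}
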